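\documentclass[12pt,oneside]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,parskip}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\df}[1]{\textbf{\textit{#1}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sphere}{\mathbf{S}}
\newcommand{\disk}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\chom}{\overline{\hom}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\lc}{\mathsf{c}}
\newcommand{\lt}{\mathsf{t}}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
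\DeclareMathOperator{\sorth}{SO}

\begin{document}

\begin{center}
{\Large
The space of cell-like maps \\
of a manifold of odd dimension at least five \\
is not an absolute neighborhood retract \par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
For every compact manifold of odd dimension at least 5, we construct a compact family of cell-like self-maps that cannot be approximated by a family factoring through a polyhedron, or through any absolute neighborhood retract (ANR).
Hence the closure of the homeomorphism group in the space of self-maps is not an ANR.
The same holds in even dimension at least 6 when the boundary is nonempty.
This gives a negative answer to a question that goes back to Haver.
It follows that either the homeomorphism group itself is not an ANR, or the approximation of cell-like maps by homeomorphisms cannot be made continuous.
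The obstruction is a sequence of Vassiliev classes of unbounded order.
\end{abstract}

\section{Introduction}

Let $M$ be a compact topological manifold with a metric.
We write $\map(M)$ for the space of continuous self-maps of $M$ with the sup-metric, $\hom(M)$ for the group of homeomorphisms, and $\chom(M)$ for the closure of $\hom(M)$ in $\map(M)$.
When $M$ is closed and has dimension at least 5, $\chom(M)$ is the space of cell-like self-maps of $M$ \cite{lacher,siebenmann}.
A metric space $A$ is an \df{absolute neighborhood retract} (ANR) when every map to $A$ from a closed subset of a metric space extends to a neighborhood of that subset.
We prove the following.

\begin{theorem}\label{theoremMain}
If $M$ is a compact manifold of odd dimension $n\geq5$, then $\chom(M)$ is not an ANR.
\end{theorem}

The failure can be seen on a single compact set.

\begin{theorem}\label{theoremCompact}
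For $M$ as above, there is a compact set $\K\subset\chom(M)$ and an $\eps>0$ such that no map $\K\to\chom(M)$ within $\eps$ of the inclusion factors through an ANR.
\end{theorem}

\begin{corollary}\label{corollaryApprox}
For $M$ and $\eps$ as above, the following hold.
\begin{enumerate}
\item No continuous map from a neighborhood of $\chom(M)$ in $\map(M)$ to $\hom(M)$ moves every point by less than $\eps$.
\item If $\hom(M)$ is an ANR, then no continuous map $\chom(M)\to\hom(M)$ moves every point by less than $\eps$.
\end{enumerate}
\end{corollary}

Kneser found a deformation retraction from $\hom(\sphere^2)$ to the orthogonal group \cite{kneser}.
Hamstrom computed the homotopy groups of the homeomorphism group of the projective plane, and conjectured that it deformation retracts to $\sorth_3$ \cite{hamstrom}.
Dobbins constructed equivariant deformation retractions in both cases \cite{dobbins}.
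In general, the ANR property is what allows one to pass from homotopy groups to such deformations.
Luke and Mason showed that $\hom(M)$ is an ANR when $M$ is a compact surface \cite{lukemason}, and Ferry and Toru\'nczyk showed this for compact Hilbert cube manifolds \cite{ferry,torunczyk77}.
For compact $n$-manifolds, \v{C}ernavski\u{\i} and Edwards and Kirby proved the weaker statement that $\hom(M)$ is locally contractible \cite{cernavskii,edwardskirby}.
Haver studied the local topology of $\chom(M)$ \cite{haver}.
Whether $\hom(M)$ and $\chom(M)$ are ANRs are long-standing problems of infinite-dimensional topology; see \cite{west}.
To our knowledge, no negative answer was known for either space in any dimension.

We also obtain a result in even dimensions.

\begin{theorem}\label{theoremBoundary}
If $M$ is a compact manifold of even dimension at least 6 with nonempty boundary, then $\chom(M)$ is not an ANR.
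\end{theorem}

\subsection{Motivation from the homeomorphism group problem}

This subsection is not used in the proofs.

The homeomorphism group problem asks whether $\hom(M)$ is an ANR.
Finite-dimensional families in $\chom(M)$ can be pushed into $\hom(M)$, so by a theorem of Toru\'nczyk \cite{torunczyk78}, a positive answer for $\chom(M)$ would give a positive answer for $\hom(M)$.
Ferry's solution for Hilbert cube manifolds rests on a continuous procedure that turns controlled homotopy equivalences into homeomorphisms \cite{ferry}.
In dimension at least 5, a single controlled homotopy equivalence or cell-like map can be approximated by a homeomorphism \cite{chapmanferry,siebenmann}, so one might hope for a similar procedure there.
Theorem \ref{theoremMain} and Corollary \ref{corollaryApprox} rule out both of these approaches in odd dimensions.

We do not settle the homeomorphism group problem itself, and we do not treat closed manifolds of even dimension.
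See Remark \ref{remarkLimits}.

Several ingredients come from earlier work.
Inverse limits of finite complexes whose bonding maps have essential composites were used by Case and Chamberlin \cite{casechamberlin}, and by Taylor in his example of a cell-like map that is not a shape equivalence \cite{taylor}.
Our families of knots are the resolutions of singular knots studied by Cattaneo, Cotta-Ramusino, and Longoni \cite{ccl}, and families of arcs in a solid torus of this kind appear in the work of Budney and Gabai \cite{budneygabai}.
Our computations with handles are modeled on Habiro's calculus of bottom tangles \cite{habiro}.

\subsection{Organization}

We work with families of embeddings of a solid torus into itself, similar to Whitehead doubles.
Composites of many such families remain nontrivial, and they lie in ever higher degrees.
The main observation is that all of these composites can be deformed into one finite complex, because twisting the foot of the solid torus has the same effect as composing once more.
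As a result, a family over that complex can be factored into arbitrarily many nested layers, at the cost of pulling back to a larger complex.
In the inverse limit, the layers are the point preimages of a family of cell-like maps.
If this family could be approximated over a finite stage, then the composites would be trivial.

Section \ref{sectionArcs} contains the computations with solid tori.
Section \ref{sectionFamily} contains the construction, along with the proofs of Theorems \ref{theoremMain} and \ref{theoremCompact} and Corollary \ref{corollaryApprox}.
Theorem \ref{theoremBoundary} is deduced in Section \ref{sectionBoundary}.

\subsection{Definitions and Notation}

Throughout, $n\geq5$ is odd, $d=n-3$, and $G=\sorth_{n-1}$.
Note that $d$ is even.
Let $\disk$ be the closed unit disk in $\R^{n-1}$.
A \df{family} is a continuous map from a compact space, and spaces of smooth embeddings have the $C^\infty$ topology.
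Homology has rational coefficients.
We write $\simeq$ for homotopy.

Besides the isotopy extension theorem, the generalized Schoenflies theorem, and Alexander's trick, we use the following results.

\begin{enumerate}
\item[(A)] \cite{cernavskii,edwardskirby}
The group $\hom(M)$ is locally contractible.

\item[(B)] \cite[Theorem 5.1]{edwardskirby}
Let $U$ be an open subset of the interior of $M$, and let $A\subset U$ be compact.
Every embedding $U\to M$ sufficiently close to the inclusion can be changed on a fixed compact subset of $U$, without changing its image, so that it becomes the identity on $A$.
The result depends continuously on the embedding, and the inclusion is left unchanged.

\item[(C)] \cite[Essay II, Sections 1 and 2]{kirbysiebenmann}
Let $O$ be a smooth manifold of dimension at least 5, possibly noncompact, and let $T$ be a closed smooth manifold.
Consider a smooth structure on $T\times[0,1]\times O$ for which the projection to $T\times[0,1]$ is a submersion, and which is the product structure over $T\times\{0\}$ and near $\partial O$.
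Then, it is isomorphic to the product structure by a diffeomorphism over $T\times[0,1]$ that is the identity over $T\times\{0\}$ and near $\partial O$.

\item[(D)] \cite{budney}
The space of long knots in $\R^n$ is $(2n-7)$-connected. In particular, it is $d$-connected.

\item[(E)] \cite{ccl}
Let $w$ be a weight system, i.e., a real function on chord diagrams that satisfies the one-term and four-term relations \cite{barnatan}.
If $w$ is nonzero on the chord diagram of a singular knot in $\R^n$ with $k$ double points, then the family of resolutions of that knot, parameterized by $(\sphere^d)^k$, is nonzero in the homology of the space of knots in $\R^n$.
Resolutions are recalled in Subsection \ref{subsectionSingular}.
\end{enumerate}

\section{Solid tori}\label{sectionArcs}

In this section we define a monoid of embeddings of a solid torus.
We then compute with two homology classes in it, the clasp and the twist.

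\subsection{Embeddings and twists}

Write points of $\R^n$ as $(y,h)\in\R^{n-1}\times\R$, and let $G$ act on $y$.
Fix a compact smooth $n$-manifold $V\subset\disk\times[0,\infty)$ that consists of a ball with one 1-handle, such that $V\cap\{h\leq2\}=\disk\times[0,2]$.
Its only corner is along $\partial\disk\times\{0\}$.
We call $\disk\times\{0\}$ the \df{foot}, and we let
\[ C=\disk\times[0,1],\qquad P=\disk\times[0,2],\qquad O=\disk^\circ\times[0,2). \]
Fix a properly embedded framed arc $\alpha\subset V$ that has both ends in the interior of the foot, meets $P$ in two vertical segments, and passes once through the handle along its core.

For $r\geq0$, let $\M_r$ be the space of smooth embeddings $e:V\to V$ such that
\[ e(y,h)=(2^{-r}Qy,h)\quad\text{on } C \]
for some $Q=\rot(e)\in G$, and such that $e(V\setminus C)\subset V\setminus C$.
For $r>0$, we also require that $e(V\setminus C)$ lie in the interior of $V$.
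Composition gives maps $\M_r\times\M_{r'}\to\M_{r+r'}$, so $\M_0$ is a monoid.
Let $\E=\{e\in\M_0:\rot(e)=1\}$, and let $\E_P$ be the set of $e\in\E$ with image in $P$.
We denote the product on $H_*(\E)$ induced by composition with a dot.

We use three kinds of special embeddings.
\begin{itemize}
\item Let $z\in\E_P$ be a vertical compression of $V$ into $\{h<2\}$.
\item Let $\sigma_r\in\M_r$ be the flow of a vector field that is $-(\log2)y$ on $P$ and points into $V$ along the boundary outside the foot.
\item Given a smooth path $\gamma:\R\to G$ that is constant on $(-\infty,1]$ and equal to $1$ near $[2,\infty)$, let $\tau_\gamma\in\M_0$ be the diffeomorphism $\tau_\gamma(y,h)=(\gamma(h)y,h)$.
When $\gamma(1)=1$, we regard $\gamma$ as an element of the loop space $\Omega G$.
\end{itemize}

\begin{lemma}\label{lemmaBasics}
The following hold.
\begin{enumerate}
\item\label{itemBundle}
The map $\rot:\M_0\to G$ is a fiber bundle with fiber $\E$ and section $s(Q)=Q\circ z$.
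Up to the direction of the loop, the holonomy along $\gamma\in\Omega G$ is $e\mapsto e\circ\tau_\gamma$.
\item\label{itemExtension}
If $r>0$ and $e,e'$ are homotopic families in $\M_r$ over a finite complex, then $e'=\Phi\circ e$ for a family of diffeomorphisms $\Phi$ in $\M_0$ that is homotopic to the identity through such families.
\item\label{itemHurewicz}
The map $e\mapsto e\circ\alpha$ is a weak equivalence from $\E$ to the space of framed arcs in $V$ that agree with $\alpha$ in $C$.
In each component of $\E$, the kernel of the rational Hurewicz map on $\pi_k$ is torsion for $k\geq2$.
The same holds for $\E_P$ and arcs in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Short paths in $G$ give a local section $Q\mapsto\tau_{\gamma}$ of $\rot$ near $1$ that consists of diffeomorphisms.
Precomposing with these gives part \ref{itemBundle}.
For part \ref{itemExtension}, first postcompose with diffeomorphisms $\tau_\gamma$ to make the homotopy constant on $C$, and then apply the isotopy extension theorem relative to $C$.

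The first claim of part \ref{itemHurewicz} is the uniqueness of collars and tubular neighborhoods, since $V$ can be isotoped relative to $C$ into any neighborhood of $C\cup\alpha$.
Next, write $V\cong V'\times[0,1]$, so that the foot is also a product with $[0,1]$.
Two framed arcs can be multiplied by squeezing them into the two halves of $V'\times[0,1]$, and joining the end of the first to the start of the second along the foot.
This makes the space of framed arcs a homotopy associative H-space whose components form a group, namely $\pi_1(V)\times\pi_1(G)$.
Hence, each component is weakly equivalent to a connected H-space, and the rational homotopy of a connected H-space injects into its homology.
The same argument applies to $P$.
\end{proof}

From now on we identify the homology of $\E$ with that of the space of framed arcs.

\subsection{Singular arcs}\label{subsectionSingular}

A \df{singular arc} is a framed immersed arc whose only singularities are $k$ double points, each with independent tangent vectors $v_1,v_2$.
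At a double point, we can separate the branches by displacing the first branch by a small vector normal to $v_1$ and $v_2$.
These vectors form a sphere $\sphere^d$ in the normal space, which we orient so that $v_1,v_2$ followed by the normal space is positive.
Doing this at every double point gives the \df{resolution}, a family of embedded arcs over $(\sphere^d)^k$.
The same definition applies to closed knots.

Since $d$ is even, the order of the double points does not affect the orientation.
Neither does the order of the two branches at a double point.
Indeed, exchanging the branches reverses the orientation of the normal space, and it also applies the antipodal map of $\sphere^d$, which has degree $-1$.
Reversing the direction of one branch reverses the orientation.

After an isotopy, all double points lie in $P$.
We can then record a singular arc by a \df{word}.
Traveling along the arc, we write $\lt$ or $\lt^{-1}$ for each pass through the handle, and we write a letter such as $\la$ or $\lb$ for each visit to a double point, using one letter for each double point.

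\begin{lemma}\label{lemmaWords}
Within a given component of $\E$, the homology class of a resolution depends only on the word.
It is unchanged by the following moves.
\begin{enumerate}
\item\label{itemCancel} Cancel $\lt\lt^{-1}$ or $\lt^{-1}\lt$.
\item\label{itemDrag} Replace both occurrences of a letter $\lb$ by $\lt^{j}\lb\lt^{-j}$.
\item\label{itemSlide} Move a subword $\la\la$ to another place in the word.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemmaCable}
Suppose that, at one double point of a resolution, we replace each branch by a thin bundle of parallel strands, and we displace the first bundle as a whole.
The homology class of the resulting family is a sum of classes of resolutions, one for each choice of a strand from each bundle, with a double point between those two strands.
The sign of a term is $(-1)^j$, where $j$ is the number of chosen strands that are directed against their branch.
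\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemmaWords}]
Regard a singular arc as a map of a graph into $V$.
Arcs with the same word give homotopic maps.
So do arcs related by move \ref{itemCancel}, or by move \ref{itemDrag}, which drags a double point around the handle.
The space of pairs of independent tangent vectors is connected, and $\sphere^{n-1}$ is simply connected, so we can take the homotopy through immersions with independent tangents at the double points.
Since $n\geq4$, a generic such homotopy has no other singularities.
Carrying the framing along, we arrive at two framings of one singular arc.
These differ by an element of $\pi_1(G)$, which is trivial when the resolutions lie in the same component.
This gives a homotopy between the resolutions.

A subword $\la\la$ can be realized by an arbitrarily small curl in a tubular neighborhood of the arc.
Once the other double points are resolved, the curl can slide along the arc, which gives move \ref{itemSlide}.
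\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmaCable}]
Let the displacement range over the ball bounded by $\sphere^d$.
For strands in general position, each pair of strands from different bundles crosses at exactly one point of this ball, and these points are distinct.
In their complement, $\sphere^d$ is homologous to the sum of small spheres around them.
Each small sphere parameterizes a resolution, and its orientation is given by the rules above.
\end{proof}

\subsection{The clasp and the twist}

The \df{clasp} is the class
\[ Y=\lb\lt\lb\lt^{-1}-\lb\lt^{-1}\lb\lt\ \in H_d(\E), \]
where both terms are framed to lie in the component of $z$.
It is a difference of two spherical classes.

Next, take an arc in the tube $\disk\times[1,2]$ that runs from bottom to top and has one double point.
Thickening its resolution gives a family over $\sphere^d$ of embeddings of the tube into itself that are standard at both ends.
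By (D), this family is homotopic to a family of framings of the straight arc.
That is, it is homotopic to $p\mapsto\tau_{\gamma(p)}$ for some $\gamma:\sphere^d\to\Omega G$.
We frame the singular arc so that $\gamma$ maps to the component of the constant loop, and we take $\gamma$ to be based.
The \df{twist} is the class $\Theta\in H_d(\E)$ of this family, extended to $V$ by the identity.

Consider families of properly embedded arcs in $V$ with both ends in the interior of the foot.
We say such a family is \df{compressible} when it is homotopic, through such families, to a family of arcs in $O$.
The ends are allowed to move.

\begin{lemma}\label{lemmaRelation}
We have $Y\cdot Y=-Y\cdot\Theta$.
Also, composing with $z$ sends $Y$ to zero in $H_d(\E_P)$.
\end{lemma}

\begin{lemma}\label{lemmaEssential}
Let $o:\sphere^d\to\E$ represent a nonzero multiple of $Y$.
For every $L\geq1$, the family $o(p_1)\circ\dots\circ o(p_L)\circ\alpha$ over $(\sphere^d)^L$ is not compressible.
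\end{lemma}

For a linear combination of words $W$, let $\beta(W)=\la W\la-\la\la W$, where $\la$ is a new letter.

\begin{proof}[Proof of Lemma \ref{lemmaRelation}]
Let $Y_i=\lb\lt^{i}\lb\lt^{-i}$ for $i=\pm1$, so that $Y=Y_1-Y_{-1}$.
We represent $Y_i$ by embeddings that are the identity on a neighborhood of $C$ and that send the handle to a thin tube around the resolved arc.
Applying these to another arc, whose double points we place in that neighborhood, replaces each pass through the handle by a strand of the tube.

Let $u,v,w$ be words that do not contain $\lt^{\pm1}$.
The arc $u\lt v\lt^{-1}w$ gives two strands with opposite directions, so by Lemma \ref{lemmaCable},
\[
Y_i\cdot(u\lt v\lt^{-1}w)
= u\,\lb\lt^{i}\lb\lt^{-i}\,vw
+ uv\,\lt^{i}\lb\lt^{-i}\lb\,w
- u\,\lb\,v\,\lt^{i}\lb\lt^{-i}\,w
- u\,\lt^{i}\lb\lt^{-i}\,v\,\lb\,w .
\]
By moves \ref{itemCancel} and \ref{itemDrag}, the second term is $uvY_{-i}w$, and the fourth term is $-u\,\lb\,v\,\lt^{-i}\lb\lt^{i}\,w$.
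The sum of the last two terms is therefore the same for $i=1$ and $i=-1$, and it cancels in $Y$.
Exchanging the directions of the two strands exchanges $Y_i$ with $Y_{-i}$ in the first two terms, and does not change the sum of the last two.
Thus, for $j=\pm1$,
\begin{equation}\label{equationLinear}
Y\cdot(u\lt^{j}v\lt^{-j}w)=j\,(uYvw-uvYw).
\end{equation}
Applying this to both terms of $Y$ gives
\begin{equation}\label{equationSquare}
Y\cdot Y=2(\la Y\la-\la\la Y)=2\beta(Y).
\end{equation}

The arc $\alpha$ meets the tube $\disk\times[1,2]$ in two strands with opposite directions, one before the pass through the handle and one after.
By Lemma \ref{lemmaCable},
\[ \Theta=\la\la\lt+\lt\la\la-2\,\la\lt\la. \]
Each of these words passes through the handle once, so $Y\cdot\Theta=\la\la Y+Y\la\la-2\,\la Y\la$.
By move \ref{itemSlide}, this is $-2\beta(Y)$, which proves the first claim.

Composing with $z$ erases the letters $\lt^{\pm1}$, so it sends $Y$ to $\lb\lb-\lb\lb=0$.
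\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmaEssential}]
By (\ref{equationLinear}), composing with $Y$ replaces a block $Y$ by $2\beta(Y)$ whenever the rest of the word has no letters $\lt^{\pm1}$.
By induction, the $L$th power of $Y$ is
\[ Y^L=2^{L-1}\beta^{L-1}(Y). \]

We now close arcs up to knots.
Embed $V$ in $\R^n$ with a thin handle.
Choose arcs $\lambda_q\subset\R^n$, for $q$ in the $(d+1)$-ball, that join the two ends of $\alpha$ and have the following properties.
Apart from its ends, $\lambda_q$ misses $P$ for all $q$, and misses $V$ for $q\in\sphere^d$.
As $q$ varies, a short piece of $\lambda_q$ is displaced across the handle, and it crosses the core exactly once, transversely.
Let $J(q,a)$ be the knot $a\cup\lambda_q$, for $q\in\sphere^d$ and $a$ an arc in $V$ with the same ends as $\alpha$.

Suppose that the family in the lemma were compressible.
By isotopy extension in a collar of the foot, the homotopy could be taken with fixed ends.
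For arcs in $O$, the map $J$ extends over the $(d+1)$-ball.
We would then have $J_*([\sphere^d]\times Y^L)=0$.

We compute this class with Lemma \ref{lemmaCable}.
Each pass $\lt^{\pm1}$ contributes, with sign $\pm1$, a double point $\lc$ whose second occurrence is on $\lambda_q$, at the end of the word.
Up to one overall sign, the block $Y$ is thereby replaced with $2(\lb\lc\lb-\lb\lb\lc)=2\beta(\lc)$, so
\[ J_*([\sphere^d]\times Y^L)=\pm2^L\beta^L(\lc)\,\lc . \]
Here the knots are unframed, so by (D), every term containing a subword $\la\la$ is zero.
Only one term remains, namely
\[ \pm2^L\ \la_L\cdots\la_1\,\lc\,\la_1\cdots\la_L\,\lc . \]

Let $s_1,s_2,s_3$ be the Pauli matrices.
Insert the tensor $\sum_j s_j\otimes s_j-3\,(1\otimes1)$ at the two ends of each chord of a diagram, multiply around the circle, and take half the trace.
This is the deframed $\mathfrak{sl}_2$ weight system \cite{barnatan}: the four-term relation holds since the tensor is invariant, and the one-term relation holds since $\sum_js_j^2=3$.
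The operator $W\mapsto\sum_js_jWs_j-3W$ sends $1$ to $0$ and sends $s_k$ to $-4s_k$.
Hence, the weight of our diagram is $(-4)^L\sum_ks_k^2=3(-4)^L\neq0$.
By (E), the class is nonzero, so the family is not compressible.
\end{proof}

\section{The family}\label{sectionFamily}

We build the set $\K$ in three stages: multiplying, nesting, and collapsing.
The first stage finds a finite complex in $\M_0$ that is closed under composition up to homotopy.
The second uses it to factor a family of embeddings into arbitrarily many layers.
The third collapses the layers to points.
In a fourth stage, smoothing, we show that nearby homeomorphisms would compress the arcs of Lemma \ref{lemmaEssential}.

\subsection{Multiplying}

Let $Z=G\vee\sphere^d$, where $1$ is the base point of $G$.
Given $\phi:Z\to\M_0$, let $\phi\cdot\phi:Z\times Z\to\M_0$ be the map $(\xi,\xi')\mapsto\phi(\xi)\circ\phi(\xi')$.

\begin{lemma}\label{lemmaMultiply}
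There are maps $\phi:Z\to\M_0$ and $\mu:Z\times Z\to Z$ such that
\[ \phi\circ\mu\simeq\phi\cdot\phi, \]
and the restriction $o$ of $\phi$ to $\sphere^d$ lies in $\E$ and represents a nonzero multiple of $Y$.
\end{lemma}

\begin{proof}
Choose $o:\sphere^d\to\E$, based at $z$, that represents $kY$ for an integer $k\neq0$.
By Lemma \ref{lemmaRelation} and Lemma \ref{lemmaBasics} part \ref{itemHurewicz}, we may choose $k$ and $o$ so that $z\circ o$ is null-homotopic in $\E_P$.
Let $\phi=s\vee o$, where $s$ is the section from Lemma \ref{lemmaBasics}, and let $q=\rot\circ\phi:Z\to G$.
Let
\[ \kappa:Z\times Z\to G\vee\sphere^{2d} \]
be given by $(\xi,\xi')\mapsto q(\xi)q(\xi')$ on $(Z\times G)\cup(G\times\sphere^d)$, and by the smash product on $\sphere^d\times\sphere^d$.

We claim that $\phi\cdot\phi\simeq(s\vee o')\circ\kappa$ for some $o':\sphere^{2d}\to\E$ representing $k^2\,Y\cdot Y$.
By the uniqueness of collars, the space of embeddings of $P$ into $V$ that are the identity on $C$ is weakly contractible, and likewise for embeddings into $P$.
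Choose a path $z_t$ of embeddings of $P$ into $P$, fixed on $C$, from $z|_P$ to the identity.
We get a homotopy from $\phi(\xi)|_P$ to the rotation $q(\xi)$ for $\xi\in Z$, by using $Q\circ z_t$ for $\xi=Q\in G$, and extending over $\sphere^d$ by contractibility.
Since $s(Q')$ has image in $P$, this gives a homotopy on $Z\times G$ from $\phi\cdot\phi$ to $s\circ\kappa$.

On $G\times\sphere^d$, the map $\phi\cdot\phi$ is $(Q,p)\mapsto Q\circ z\circ o(p)$.
Choose a homotopy $H_t$ in $\E_P$ from $z\circ o$ to the constant $z$ that follows the path $z_t\circ z$ at the base point.
Then, $Q\circ H_t(p)$ is a homotopy on $G\times\sphere^d$, and it agrees with the previous homotopy on the overlap.
On $\sphere^d\vee\sphere^d$ these homotopies stay in $\E$, so they extend within $\E$ over $\sphere^d\times\sphere^d$.
The resulting map on $\sphere^d\times\sphere^d$ factors through a map $o'$ on the smash product, and its homology class has not changed.
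This proves the claim.

Let $x\in\pi_{d+1}(G)$ be adjoint to the map $\gamma$ that defines $\Theta$, and let $\iota\in\pi_d(Z)$ be the class of $\sphere^d$.
Consider the Whitehead product $[x,\iota]\in\pi_{2d}(Z)$.
The homotopy fiber of $q$ is $(\Omega G\times\sphere^d)/(\Omega G\times *)$, and $[x,\iota]$ lifts to this fiber with Hurewicz image $\pm[\gamma]\times[\sphere^d]$.
To see this, we may assume by naturality that $G$ is replaced with $\sphere^{d+1}$ and $x$ with the identity.
Then, $[x,\iota]$ is the attaching map of the top cell of $\sphere^{d+1}\times\sphere^d$, and attaching that cell changes the homotopy fiber to $\sphere^d$, so the lift generates the integral homology of the fiber in degree $2d$.

By Lemma \ref{lemmaBasics} part \ref{itemBundle}, the map of fibers induced by $\phi$ sends $(\gamma',p)$ to $o(p)\circ\tau_{\gamma'}$, up to the direction of the loop $\gamma'$.
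Hence, $\phi_*[x,\iota]=[s_*x,o]$ comes from an element of $\pi_{2d}(\E)$ with Hurewicz image $\pm k\,Y\cdot\Theta=\mp k\,Y\cdot Y$, by Lemma \ref{lemmaRelation}.
By Lemma \ref{lemmaBasics} part \ref{itemHurewicz}, there is an integer $a\neq0$ such that
\[ a\,o'=\pm ak\,[s_*x,o]\quad\text{in }\pi_{2d}(\M_0). \]
Now precompose $o$ with a map of degree $a$, and redefine $\phi$ accordingly.
This replaces $o'$ with $a^2o'=\pm ak\,[s_*x,a\,o]$, which is the image of $\pm ak\,[x,\iota]$ under the new $\phi$.
The lemma holds with $\mu=(\id_G\vee\,\pm ak\,[x,\iota])\circ\kappa$.
\end{proof}

\subsection{Nesting}

Let $X_m=Z^{2^m}$ for $m\geq0$.
Let $\pi:X_{m+1}\to X_m$ apply $\mu$ to the coordinates $2j-1$ and $2j$ for each $j$.
Let $K$ be the inverse limit of the $X_m$, which is a nonempty compact metric space.
We regard a family over $X_m$ also as a family over later stages and over $K$, by pulling back.
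Let $\phi_m:Z\to\M_{2^{-m}}$ be given by $\phi_m(\xi)=\phi(\xi)\circ\sigma_{2^{-m}}$.

\begin{lemma}\label{lemmaNest}
There are families $e_{m,j}:X_m\to\M_{2^{-m}}$, for $1\leq j\leq2^m$, such that $e_{m,j}\simeq\phi_m\circ\pr_j$ and
\[ e_{m,j}=e_{m+1,2j-1}\circ e_{m+1,2j}\quad\text{as families over }X_{m+1}. \]
\end{lemma}

\begin{proof}
Let $e_{0,1}=\phi_0$, and suppose that the $e_{m,j}$ have been defined.
Let $r=2^{-m-1}$.
The homotopy $\phi(\xi)\circ\sigma_t\circ\phi(\xi')\circ\sigma_{2r-t}$, for $0\leq t\leq r$, stays in $\M_{2r}$.
Together with Lemma \ref{lemmaMultiply}, this shows that over $X_{m+1}$, the family $e_{m,j}$ is homotopic to $e'\circ e''$, where $e'=\phi_{m+1}\circ\pr_{2j-1}$ and $e''=\phi_{m+1}\circ\pr_{2j}$.
By Lemma \ref{lemmaBasics} part \ref{itemExtension}, we have $e_{m,j}=\Phi\circ e'\circ e''$ with $\Phi$ homotopic to the identity.
Let $e_{m+1,2j-1}=\Phi\circ e'$ and $e_{m+1,2j}=e''$.
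\end{proof}

For $k\in K$ and a dyadic rational $r=j/2^m\in[0,1]$, let
\[ V_r(k)=[e_{m,1}(k)\circ\dots\circ e_{m,j}(k)](V), \]
with $V_0(k)=V$.
By Lemma \ref{lemmaNest}, this depends on $r$ but not on the choice of $m$.
Note that $V_r(k)\cap C=2^{-r}\disk\times[0,1]$.

\subsection{Collapsing}

Choose a chart $\R^n$ in the interior of $M$, let $B$ be the closed ball of radius 3 in this chart, and let $\nu=(0,\dots,0,1)$.
Embed $V$ smoothly in $B$ as follows.
The set $V\setminus C$ goes into the open unit ball.
A point $(y,h)\in C$ goes to $(3-2h)u(y)$, where $u:\disk\to\sphere^{n-1}$ is an embedding that sends $2^{-r}\disk$ to the cap $\{u:2u_n\geq2r-1\}$ for each $r\in[0,1]$.
In particular, the foot lies on $\partial B$.

For $r<r'$, the set $V_{r'}(k)$ lies in the interior of $V_r(k)$ relative to $B$.
Let
\[ \rho_k(x)=2\sup\{r:x\in V_r(k)\}-1\quad\text{for }x\in B, \]
where the supremum of the empty set is 0.
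The set $\{(k,x):x\in V_{r'}(k)\}$ is closed in $K\times B$, and it lies in the interior of the corresponding set for $r$.
As in Urysohn's lemma, $\rho_k(x)$ is therefore jointly continuous in $k$ and $x$.
For $|x|\geq1$, we have $\rho_k(x)=\rho_*(x/|x|)$, where $\rho_*(x)=\max(-1,\min(1,2x_n))$.
Define $f_k:M\to M$ to be the identity outside $B$, and on $B$ let
\[
f_k(x)=\begin{cases}
\rho_k(x)\,\nu & |x|\leq1\\
(|x|-1)\dfrac{2x}{|x|}+(2-|x|)\,\rho_k(x)\,\nu & 1\leq|x|\leq2\\
x & |x|\geq2.
\end{cases}
\]
Let $\K=\{f_k:k\in K\}$.

\begin{lemma}\label{lemmaCollapse}
The map $f_k$ depends continuously on $k\in K$ and satisfies the following.
\begin{enumerate}
\item\label{itemSides}
It sends $V_1(k)$ into $B^+=B\cap\{x_n\geq1\}$, and sends $\overline{B\setminus V}$ into $B^-=B\cap\{x_n\leq-1\}$.
\item\label{itemLimit}
It is a uniform limit of homeomorphisms supported in $B$. In particular, $\K\subset\chom(M)$.
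\end{enumerate}
\end{lemma}

\begin{proof}
Continuity and part \ref{itemSides} follow from the formula, since $\rho_k=1$ on $V_1(k)$ and $\rho_k=-1$ on $\overline{B\setminus V}$.

Let $f_*$ be given by the same formula as $f_k$, but with $\rho_*$ in place of $\rho_k$ on the unit ball.
The half-open segments from $\rho_*(u)\nu$ to $2u$, for $u\in\sphere^{n-1}$, partition the complement of the segment $[-\nu,\nu]$ in the ball of radius 2.
Let $\chi(x)$ be $2x$, or $2x/|x|$, or $x$, in the three cases of the formula.
For $0<\eta<1$, the map $(1-\eta)f_*+\eta\chi$ sends the shell $1\leq|x|\leq2$ bijectively onto the outer parts of these segments.
It is injective on the unit ball, which it sends onto the remaining region.
Hence, it is a homeomorphism, and $f_*$ is a limit of homeomorphisms supported in $B$.

Now fix $k$ and $m$, and let $L=2^m$.
There is a rotationally symmetric half-ball $H\subset O$ whose relative interior contains $[z\circ\sigma_{1/L}](V)$, and which meets $C$ in $2^{-1/(2L)}\disk\times[0,1]$.
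Since $Z$ is connected, $e_{m,j}(k)$ lies in the same component as $z\circ\sigma_{1/L}$.
By Lemma \ref{lemmaBasics} part \ref{itemExtension}, a diffeomorphism in $\M_0$ carries $H$ to a half-ball between $[e_{m,j}(k)](V)$ and $V$.
Applying $e_{m,1}(k)\circ\dots\circ e_{m,j-1}(k)$ gives a half-ball between $V_{j/L}(k)$ and $V_{(j-1)/L}(k)$.
Its frontier meets the unit ball in a smooth $(n-1)$-disk $\Delta_j$, whose boundary is the latitude $2u_n=(2j-1)/L-1$.

The disks $\Delta_j$ are disjoint, so by the generalized Schoenflies theorem, they cut the unit ball into balls.
By Alexander's trick, there is a homeomorphism $g$ supported in the unit ball that sends each $\Delta_j$ to the flat disk with the same boundary.
On each piece, $\rho_k$ and $\rho_*\circ g$ take values in a common interval of length at most $4/L$.
Thus, $f_k$ is within $4/L$ of $f_*\circ g$ in the chart.
Since $m$ is arbitrary, part \ref{itemLimit} holds.
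\end{proof}

\subsection{Smoothing}

Let $U=\{x\in\R^n:2<|x|<4\}$.
For $e\in\M_1$ and $f\in\map(M)$, we say that $f$ \df{$\delta$-separates} $e$ when the following hold:
$f$ moves each point of $\overline U$ by less than $\delta$,
it sends $e(V)$ into the open $\delta$-neighborhood of $B^+$,
and it sends $\overline{B\setminus V}$ into the open $\delta$-neighborhood of $B^-$.
This is an open condition on the pair $(e,f)$.
By Lemma \ref{lemmaCollapse}, $f_k$ $\delta$-separates $e_{0,1}(k)$ for every $\delta>0$.

\begin{lemma}\label{lemmaSmooth}
There is $\delta>0$ with the following property.
Let $T$ be a closed smooth manifold, and let $e:T\to\M_1$ and $f:T\to\chom(M)$ be families such that $f(p)$ $\delta$-separates $e(p)$ for all $p\in T$.
Then, the family of arcs $e(p)\circ\alpha$ is compressible.
\end{lemma}

\begin{proof}
First, we replace $f$ with a family of homeomorphisms.
The sup-metric on $\hom(M)$ is invariant under right multiplication.
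Hence, by (A), for each $\eta>0$ there is $\eta'>0$ such that every map from a sphere to $\hom(M)$ whose image has diameter less than $\eta'$ extends over the ball with image of diameter less than $\eta$.
Triangulate $T$ finely, choose a homeomorphism close to $f(p)$ at each vertex $p$, and extend over one skeleton at a time.
This takes only $\dim T$ steps, so we get a family $g:T\to\hom(M)$ as close to $f$ as we like.
In particular, we may assume that $g(p)$ $\delta$-separates $e(p)$ for all $p$.

For $\delta$ small enough, independent of $T$, we can use (B) to change $g(p)$ within $U$ so that it is the identity for $5/2\leq|x|\leq7/2$ and is still close to the inclusion on $U$.
Then, $g(p)$ maps $B$ to itself.
On $U$, the sets $[e(p)](V)$ and $\overline{B\setminus V}$ lie in $B^+$ and $B^-$ respectively, so for small $\delta$,
\[ g(p)\big([e(p)](V)\big)\subset\{x_n>0\},\qquad g(p)\big(\overline{B\setminus V}\big)\subset\{x_n<0\}. \]

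The union over $p\in T$ of the sets $g(p)([e(p)](V))$ is a compact subset of $B\cap\{x_n>0\}$.
Choose a radial isotopy $\theta_t$, with compact support in $B^\circ\cap\{x_n>0\}$, that starts at the identity and pushes this set into $\{|x|>5/2\}$.
Let
\[ \psi_{p,t}=g(p)^{-1}\circ\theta_t\circ g(p). \]
This is a family of topological isotopies supported in a compact subset of the interior of $V$.
Also, $\psi_{p,1}$ sends $[e(p)](V)$ into $B\cap\{|x|>5/2,\ x_n>0\}$, which lies in $O$.

Let $O_{p,t}=\psi_{p,t}^{-1}(O)$.
These sets form an open subset of $T\times[0,1]\times V$, so their union is a smooth manifold that submerses onto $T\times[0,1]$.
The maps $\psi_{p,t}$ identify it topologically with $T\times[0,1]\times O$, and they are the identity at $t=0$ and near $\partial O$.
By (C), there is a smooth family of diffeomorphisms $j_{p,t}:O\to O_{p,t}$ that are the identity at $t=0$ and near $\partial O$.
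Since $[e(p)](V)\subset O_{p,1}$, we have a family of arcs
\[ j_{p,t}\circ j_{p,1}^{-1}\circ e(p)\circ\alpha . \]
At $t=1$ this is $e(p)\circ\alpha$, and at $t=0$ it lies in $O$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem \ref{theoremCompact}]
The set $\K$ is compact and lies in $\chom(M)$ by Lemma \ref{lemmaCollapse}.
Let $\eps=\delta/2$, with $\delta$ from Lemma \ref{lemmaSmooth}.
Suppose that some map within $\eps$ of the inclusion of $\K$ factors through an ANR $A$.
Then, there are maps $a:K\to A$ and $b:A\to\chom(M)$ such that $b(a(k))$ $\delta$-separates $e_{0,1}(k)$ for all $k\in K$.

Let $\widehat K$ be the inverse limit of the spaces $X_0\sqcup\dots\sqcup X_m$, where the bonding maps are $\pi$ on the last summand and the identity on the others.
This is a compact metric space that consists of the closed set $K$ and a copy of each $X_m$.
Every neighborhood of $K$ contains $X_m$ for all large $m$, and $e_{0,1}$ is defined and continuous on all of $\widehat K$.
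Since $A$ is an ANR, $a$ extends to a neighborhood of $K$.
Since $\delta$-separation is an open condition, there is an $m$ such that $b(a(\xi))$ is defined and $\delta$-separates $e_{0,1}(\xi)$ for all $\xi\in X_m$.

Let $L=2^m$ and $T=(\sphere^d)^L\subset X_m$.
By Lemma \ref{lemmaSmooth}, the family $e_{0,1}\circ\alpha$ over $T$ is compressible.
By Lemma \ref{lemmaNest}, over $T$ we have
\[ e_{0,1}=e_{m,1}\circ\dots\circ e_{m,L}\simeq o(p_1)\circ\sigma_{1/L}\circ\dots\circ o(p_L)\circ\sigma_{1/L}. \]
Running each flow $\sigma$ back to time 0 shows that the family $o(p_1)\circ\dots\circ o(p_L)\circ\alpha$ is compressible.
This contradicts Lemma \ref{lemmaEssential}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremMain}]
The inclusion of $\K$ factors through $\chom(M)$, so by Theorem \ref{theoremCompact}, this space is not an ANR.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollaryApprox}]
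Since $M$ is a compact ANR, $\map(M)$ is an ANR, and so is each of its open subsets.
A map as in either part of the corollary would restrict to a map on $\K$ that is within $\eps$ of the inclusion.
In the first part this map factors through an open subset of $\map(M)$, and in the second part it factors through $\hom(M)$.
Both contradict Theorem \ref{theoremCompact}.
\end{proof}

\section{Manifolds with boundary}\label{sectionBoundary}

The maps in $\K$ are limits of homeomorphisms supported in a ball.
Hence, in odd dimension at least 5, the closure of the group of homeomorphisms that fix $\partial M$ also contains $\K$, and is not an ANR.
For a ball, this closure is contractible by Alexander's trick, but is not an absolute retract.
We now apply the same trick along a collar.

\begin{proof}[Proof of Theorem \ref{theoremBoundary}]
The manifold $\partial M$ is closed and has odd dimension at least 5.
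Let $B\subset\partial M$ and $\K\subset\chom(\partial M)$ be as in Section \ref{sectionFamily}, and choose a collar $\partial M\times[0,1]$ in $M$.
Given a self-map $f$ of $B$ that is the identity on $\partial B$, define $\widetilde f\in\map(M)$ by
\[ \widetilde f(x,t)=\Big((1-t)\,f\big(\tfrac{x}{1-t}\big),\ t\Big)\quad\text{for }t<1\text{ and }x\in(1-t)B, \]
and by the identity elsewhere.
The map $f\mapsto\widetilde f$ is continuous and sends homeomorphisms to homeomorphisms.
By Lemma \ref{lemmaCollapse} part \ref{itemLimit}, it sends $\K$ into $\chom(M)$.
Restriction to the boundary is a continuous map $\chom(M)\to\chom(\partial M)$ that sends $\widetilde f$ to $f$.
Thus, the inclusion of $\K$ factors through $\chom(M)$, which is not an ANR by Theorem \ref{theoremCompact}.
\end{proof}

\begin{remark}\label{remarkLimits}
The parity of $n$ enters through the symmetry between the two branches at a double point, which is needed for the cancellation in (\ref{equationLinear}).
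For even $n$ that cancellation fails, so a different family would be needed for closed manifolds.
Also, the maps $f_k$ collapse an entire ball to an arc, so they do not give a counterexample to the homeomorphism group problem.
By Theorem \ref{theoremCompact}, they would give one if the family $f_k$ could be approximated within $\eps$ by a continuous family of homeomorphisms.
We do not know whether it can.
\end{remark}

\end{document}
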